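\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sN}{\mathsf{N}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\dist}{dist}

\title{Catalan numbers and critical exponents\\ for diagonals of positive rational power series}
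\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Diagonals of subtraction-free rational power series count tilings and constrained words, and their coefficients are sums of products of binomial coefficients. Garrabrant and Pak conjectured in 2014 that the Catalan numbers cannot be obtained in this way. We prove this conjecture, even when positive real weights are allowed. More generally, an algebraic series of this kind is either a polynomial or infinite at its radius of convergence. We also show that the critical exponents of these diagonals are exactly the dyadic rationals, which disproves a second conjecture of Garrabrant and Pak and proves its corrected form. Finally, we give a sharp bound in terms of differential equations: if the diagonal satisfies a linear equation of order~$r$, then its exponents are at least~$-r/2$.
\end{abstract}

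\section{Introduction}

The diagonal of a rational power series satisfies a linear differential equation with polynomial coefficients. Lipshitz~\cite{Lip} proved this for the diagonals of all D-finite power series, and Chen, Chyzak, Ma, and Zhu~\cite{CCMZ} obtained single-exponential bounds on the order and degree of the equation. Much less is known about the converse question of which D-finite series are diagonals. When arbitrary rational series are allowed, Christol's conjecture~\cite{Chr15} predicts that global boundedness is the only condition.

In enumerative combinatorics one asks the converse question for \emph{$\bN$-rational} series, which are built from the variables without subtraction. Garrabrant and Pak~\cite{GP} proved that the coefficient sequences of their diagonals are exactly the multiple sums of products of binomial coefficients, and also exactly the numbers of tilings of a strip by a finite set of tiles with possibly irrational lengths. Such sequences also arise when counting runs of Parikh automata~\cite{BCKN}. The central binomial coefficients, the Delannoy numbers, and the Ap\'ery numbers are examples. For $\bN$-rational series in one variable, there is a complete description, due to Berstel and Soittola~\cite{Soi}.

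Garrabrant and Pak made two conjectures about this class. The first \cite[Conjecture~4.6]{GP} says that it does not contain the Catalan numbers
\[
C_n=\frac1{n+1}\binom{2n}{n}=\binom{2n}{n}-\binom{2n}{n-1}
\]
(see also \cite{Pak} and \cite[\S5.2]{Mel}). In other words, no binomial sum for~$C_n$ avoids both division and subtraction. They showed that the obvious approaches fail: the class contains sequences asymptotic to~$KC_n$ with $K$ arbitrarily close to~$1$, and it contains a sequence congruent to~$C_n$ modulo any given integer. The second conjecture \cite[Conjecture~4.5]{GP} says that, on suitable arithmetic progressions, a sequence of the class satisfies
\begin{equation}\label{eq:asympt}
a_n\sim K\lambda^n n^\alpha(\log n)^\beta
\end{equation}
with a \emph{critical exponent}~$\alpha$ in~$\frac12\bZ$.

We settle both conjectures. The results hold for \emph{positive diagonals}, in which arbitrary positive real weights are allowed (Definition~\ref{def:positive}).

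The main contribution is a proof of the first conjecture (Theorem~\ref{thm:catalan}). It rests on a general principle that links congruences to growth (Theorem~\ref{thm:domination}): a sequence that can be extracted from a positive diagonal modulo all large primes cannot grow faster than that diagonal. We deduce that an algebraic positive diagonal is a polynomial or is infinite at its radius of convergence (Theorem~\ref{thm:algebraic}). This excludes the Motzkin, Schr\"oder, and Fuss--Catalan numbers, and the numbers of rooted planar maps. The principle also applies to transcendental series, such as those that count tensor invariants (Corollary~\ref{cor:invariants}).

Next, we prove that \eqref{eq:asympt} always holds, and that the exponents that occur are exactly the elements of~$\bZ[1/2]$ (Theorem~\ref{thm:dyadic}). The second conjecture is therefore false as stated, and true once half-integers are replaced by dyadic rationals. For algebraic positive diagonals, the exponents are exactly the non-negative dyadic rationals and the numbers $-\frac12,-\frac14,-\frac18,\dots$

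Lastly, we relate the exponent to the differential equation. If $\ell$ is the highest power of~$\log t$ in the solutions at the origin of the minimal equation of a positive diagonal, then $\alpha\ge-(\ell+1)/2$ (Theorem~\ref{thm:order}). In particular, every annihilating operator has order at least~$-2\alpha$. This lower bound is sharp, and it fails without positivity.

These statements may be compared with the theorem of Banderier and Drmota~\cite{BD} on series defined by positive systems of polynomial equations. Their exponents are dyadic too, and our examples use the same device of critical composition. The two classes are nevertheless quite different: the Catalan exponent~$-3/2$ is the typical one in their setting, whereas it is impossible for an algebraic positive diagonal.

Several tools are borrowed. Finite-dimensional spaces stable under Cartier operators are classical in the study of diagonals modulo a fixed prime~\cite{DL}. The explicit space that we use for algebraic series is that of Bostan, Caruso, Christol, and Dumas~\cite{BCCD}. Congruences modulo all large primes were used by Bostan, Straub, and Yurkevich~\cite{BSY} to show that certain sequences are not constant terms. Harder and Kramer-Miller~\cite{HK} used the integer~$\ell$ to bound the number of variables of a diagonal from below. The idea of reading a Hodge filtration from the asymptotics of integrals goes back to Varchenko~\cite{Var}.

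Section~\ref{sec:blocks} gives the definitions and a normal form for positive diagonals. Section~\ref{sec:cartier} treats the Catalan numbers and algebraic series, and Section~\ref{sec:dyadic} determines the exponents. The bound in terms of differential equations is proved in Section~\ref{sec:order}. Only that section uses Hodge theory, and the others do not depend on it.

\section{Positive rational series, binomial sums, and diagonals}\label{sec:blocks}

We use multi-index notation, and $[z^\nu]F$ denotes the coefficient of~$z^\nu$ in~$F$. For non-negative quantities, $u\ll v$ means $u=O(v)$, and $u\asymp v$ means $u\ll v\ll u$.

\begin{definition}[Positive diagonals]\label{def:positive}
The \emph{positive rational series} form the smallest subset of $\bR[[z_1,\dots,z_d]]$ that contains the variables and the non-negative constants, and is closed under sums, products, and the operation $F\mapsto1/(1-F)$ for $F(0)=0$. Restricting the constants to~$\bN$ gives the \emph{$\bN$-rational series}. A \emph{positive diagonal} is a series
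\[
\Delta(F):=\sum_{n\ge0}\bigl([z_1^n\cdots z_d^n]F\bigr)\,t^n ,
\]
where $F$ is a positive rational series in any number of variables.
\end{definition}

\begin{notation}
Let $J$ be a finite set, partitioned into non-empty \emph{parts}~$I_i$, and let $x_j>0$ for $j\in J$. For $k\in\bN^J$, put
\[
S_i(k):=\sum_{j\in I_i}k_j,\qquad
w(k):=x^k\prod_i\frac{S_i(k)!}{\prod_{j\in I_i}k_j!}.
\]
\end{notation}

\begin{definition}[Blocks]\label{def:block}
A \emph{block} consists of such data with $J\ne\emptyset$, a matrix $A\in\bZ_{>0}^{d\times J}$ with columns~$A_j$, and a vector $c\in\bZ^d$, subject to the condition
\begin{equation}\label{eq:interior}
Ag=Mc\qquad\text{for some $g\in\bZ_{>0}^J$ and some integer $M\ge1$.}
\end{equation}
Its \emph{block sequences} are defined for $b\in\bZ^d$ and $n\in\bN$ by
\begin{equation}\label{eq:block}
u_b(n):=\sum_{\substack{k\in\bN^J\\ Ak=nc+b}}w(k)
=[z^{nc+b}]\prod_i\frac1{Q_i},
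\qquad Q_i:=1-\sum_{j\in I_i}x_jz^{A_j}.
\end{equation}
We write $\cP$ for the set of series $\sum a_nt^n$ with $a_n\ge0$ such that, for large~$n$, the sequence~$a_n$ is a finite linear combination of block sequences with positive coefficients. Different terms may come from different blocks.
\end{definition}

If $\sum a_nt^n$ lies in~$\cP$, then so does each of its \emph{sections} $\sum a_{mn+r}t^n$: replace $(c,b)$ by $(mc,b+rc)$.

The first half of the next proof is a weighted version of the passage from diagonals to binomial sums in~\cite{GP}. The second half secures condition~\eqref{eq:interior}.

\begin{lemma}\label{lem:normal}
Every positive diagonal lies in~$\cP$.
\end{lemma}

\begin{proof}
Call a function of $\nu\in\bN^q$ \emph{good} if it is a positive linear combination of functions
\[
\nu\mapsto\sum_{k\in\bN^J,\ Ak=B\nu+b}w(k),
\]
where $A$, $B$, $b$ have integer entries of any sign and every sum is finite. Powers $x^{\nu_1}$, binomial coefficients $\binom{\nu_1+\nu_2}{\nu_1}$, and indicator functions of affine equations over~$\bZ$ are good. Good functions are closed under sums, products, and affine substitutions with coefficients in~$\bN$. They are also closed under summation over one variable when finitely many terms are non-zero: that variable becomes a part of size one and weight~$1$.

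By induction on the construction of a positive rational series~$F$, the function $(\nu,m)\mapsto[z^\nu]F^m$ is good. Indeed, we have $(FG)^m=F^mG^m$ and
\[
(F+G)^m=\sum_{i+j=m}\binom{i+j}{i}F^iG^j,\qquad
\frac1{(1-F)^m}=\mathbf 1_{m=0}+\sum_{\substack{i,j\ge0\\ i+1=m}}\binom{i+j}{i}F^j .
\]
Hence the coefficient sequence of~$\Delta(F)$ is a positive combination of finite sums $\sum_{Ak=nc+b}w(k)$.

Consider one such sum that is not identically zero. We may assume that one of the~$k_j$ is constrained to equal~$n$. Finiteness shows that $A$ has no non-zero kernel vector in~$\bR_{\ge0}^J$. Let $J'$ be the set of coordinates that do not vanish identically on the rational cone $\{k\in\bR^J_{\ge0}\mid Ak\in\bR_{\ge0}\,c\}$. The other coordinates are bounded on the polyhedron $\{(k,n)\ge0\mid Ak=nc+b\}$, because they vanish on its recession cone. If $J'$ is empty, then $n$ is bounded and the sum is eventually zero. Otherwise some $g\in\bN^J$ with support~$J'$ satisfies $Ag=Mc$ with $M\ge1$.

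Split the sum according to the values of the coordinates outside~$J'$. Suppose that, in a part meeting~$J'$, the fixed coordinates add up to~$m$ and the others to~$S$. The multinomial coefficient of this part is a constant times $\binom{S+m}{m}$ times the multinomial coefficient of the remaining coordinates. Replace $\binom{S+m}{m}$ by a sum over new variables $l_0,\dots,l_m\in\bN$ with $l_0+\dots+l_m=S$, each forming a part of weight~$1$. A multiple of~$g$ extends to a vector satisfying~\eqref{eq:interior} for the new system.

The new matrix still has no non-zero non-negative kernel vector. By Gordan's theorem, the linear forms that are positive on all its columns form a non-empty open cone. Such a cone contains a basis of the dual lattice. In the corresponding coordinates, the matrix has positive entries.
\end{proof}

Positivity will be used through the following property: changing~$b$ cannot increase the order of growth.

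\begin{lemma}\label{lem:shift}
Let $u_b$ be a non-zero block sequence. For every $b'\in\bZ^d$, there are $K>0$ and $N\in\bN$ such that $u_{b'}(n)\le K\,u_b(n+N)$ for all $n\in\bN$.
\end{lemma}

\begin{proof}
We may assume $u_{b'}\ne0$. Then $b$ and~$b'$ both lie in $A\bZ^J+\bZ c$, so $Ah=Nc+b-b'$ for some $(h,N)\in\bZ^J\times\bZ$. After adding a large multiple of the pair $(g,M)$ from~\eqref{eq:interior}, we have $h\in\bN^J$ and $N\in\bN$. The map $k\mapsto k+h$ injects the terms of~$u_{b'}(n)$ into those of~$u_b(n+N)$. Multinomial coefficients are non-decreasing in each entry, so $w(k+h)\ge x^hw(k)$.
\end{proof}

We close this section with the usual integral representation~\cite{Chr85}. For a block, let $U\subset(\bC^*)^d$ be the open set where no~$Q_i$ vanishes, and let $U_t$ be the fibre of the function $t=z^c$ on~$U$. For small~$t$, the set $\gamma_t:=\{z\in U_t\mid |z_1|=\dots=|z_d|\}$ is a compact $(d-1)$-cycle close to the origin. For a regular function~$R$ on~$U$ and a suitable orientation, Cauchy's formula gives
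\begin{equation}\label{eq:period}
\langle R\rangle:=\sum_{n\in\bZ}\bigl([z^{nc}]R\bigr)\,t^n
=\frac1{(2\pi\mathrm i)^{d-1}}\int_{\gamma_t}R\,
\frac{dz_1/z_1\wedge\dots\wedge dz_d/z_d}{dt/t}.
\end{equation}
By the regularity and monodromy theorems for Picard--Fuchs equations~\cite{Katz}, these series are annihilated by Fuchsian operators with rational exponents. The same therefore holds for all elements of~$\cP$.

\section{Cartier operators and the Catalan numbers}\label{sec:cartier}

The aim of this section is the following theorem and its extension to algebraic series.

\begin{theorem}[Garrabrant--Pak conjecture]\label{thm:catalan}
The series $\sum C_nt^n$ does not lie in~$\cP$. In particular, it is not the diagonal of an $\bN$-rational series, or of a positive rational series, in any number of variables.
\end{theorem}

\subsection{A stable space of dominated series}

Let $\bF$ be a finite field of characteristic~$p$. The \emph{Cartier operators} on~$\bF((t))$ are
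\[
\Lambda_r\Bigl(\sum_n a_nt^n\Bigr):=\sum_n a_{pn+r}^{1/p}\,t^n\qquad(0\le r<p).
\]
The series $g_r=\Lambda_rg$ are the only ones for which $g=\sum_{r<p}t^rg_r^p$.

\begin{notation}
Consider finitely many series with coefficients in a finitely generated subring of~$\bC$. The quotient of this ring by a maximal ideal~$\fm$ is a finite field~$\bF$, and every large prime~$p$ occurs as its characteristic. We denote reduction modulo~$\fm$ by a bar. A statement holds \emph{for generic~$\fm$} if it holds for all~$\fm$ once the ring has been replaced by a suitable larger finitely generated ring. If the series span a $\bC$-vector space~$W$, we write $\overline W$ for the $\bF$-span of their reductions. For generic~$\fm$, this does not depend on the spanning set.
\end{notation}

Linearly independent series remain independent for generic~$\fm$, since it suffices to invert one non-zero minor of their coefficient matrix. This has two consequences. First, $\overline{W\cap W'}=\overline W\cap\overline{W'}$ for generic~$\fm$. Second, if $\bar g\in\overline W$ for generic~$\fm$, then $g\in W$.

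\begin{definition}[Domination]
A series $\sum v_nt^n$ is \emph{dominated} by a series $\sum a_nt^n$ with $a_n\ge0$ if there are $K$ and~$N$ such that $|v_n|\le K(a_n+\dots+a_{n+N})$ for all large~$n$.
\end{definition}

\begin{theorem}[Domination Theorem]\label{thm:domination}
Every $f\in\cP$ lies in a finite-dimensional space $W\subset\bC[[t]]$, spanned by series over a finitely generated ring, such that:
\begin{enumerate}
\item every element of~$W$ is dominated by~$f$;
\item for generic~$\fm$, the space~$\overline W$ is stable under all Cartier operators.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $f$ as a polynomial of degree at most~$n_0$ plus a positive combination of generating series of non-zero block sequences. For each such sequence~$u_{b_0}$, choose a norm on~$\bR^d$ and a number
\[
B\ge\max\Bigl(\|b_0\|,\ \|c\|+\sum_j\|A_j\|\Bigr).
\]
Let $W$ be spanned by $1,t,\dots,t^{n_0}$ and by the series $\sum_nu_b(n)t^n$ with $\|b\|\le B$, taken over all the blocks involved. The first property follows from Lemma~\ref{lem:shift}.

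For the second, the span of $1,\dots,t^{n_0}$ is clearly stable. Lucas' congruence for multinomial coefficients gives
\[
w(pk+e)\equiv w(k)^p\,w(e)\pmod\fm\qquad
\bigl(k\in\bN^J,\ e\in\{0,\dots,p-1\}^J\bigr).
\]
The equation $A(pk+e)=(pn+r)c+b$ is equivalent to $Ak=nc+b_e$, where $b_e:=(b+rc-Ae)/p$. Therefore
\[
u_b(pn+r)\equiv\sum_{e\,:\,b_e\in\bZ^d}w(e)\,u_{b_e}(n)^p\pmod\fm .
\]
If $\|b\|\le B$ and $0\le r<p$, then $\|b_e\|\le(B+(p-1)B)/p=B$. Taking $p$th roots proves the stability.
\end{proof}

The important point is that one space~$W$ serves for all primes.

\begin{cor}\label{cor:criterion}
Let $f=\sum a_nt^n\in\cP$ and $g=\sum v_nt^n$ have integer coefficients. Suppose that there are integers $r\ge0$ and $q\ne0$ such that $a_{pn+r}\equiv qv_n\pmod p$ for all~$n$ and all large primes~$p$. Then $g$ is dominated by~$f$.
\end{cor}

\begin{proof}
For generic~$\fm$, we have $\bar g=q^{-1}\Lambda_r\bar f\in\overline W$. Hence $g\in W$.
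\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:catalan}]
For every prime~$p$,
\[
C_{pn}=\frac1{pn+1}\binom{2pn}{pn}\equiv\binom{2n}{n}=(n+1)\,C_n\pmod p .
\]
If $\sum C_nt^n$ were in~$\cP$, Corollary~\ref{cor:criterion} would give $(n+1)C_n\ll C_n+\dots+C_{n+N}$ for some~$N$. The right-hand side is~$O(C_n)$ because $C_{n+1}\le4C_n$. This is a contradiction. The second assertion follows from Lemma~\ref{lem:normal}.
\end{proof}

The Catalan numbers count tensor invariants of~$\mathrm{SU}(2)$, and the same argument applies to every semisimple group.

\begin{cor}\label{cor:invariants}
Let $V$ be a finite-dimensional representation on which a compact connected semisimple Lie group~$G$ acts non-trivially. Put $a_n:=\dim(V^{\otimes n})^G$. Then $\sum a_nt^n\notin\cP$.
\end{cor}

\begin{proof}
Replacing $G$ by its image, we may assume that $V$ is faithful. Let $d\ge1$ be the rank of~$G$, and let $P$ be the character of~$V$ on a maximal torus. Weyl's integration formula reads $a_n=\ct(P^nQ)$, where $\ct$ is the constant term. Here $Q$ is a Laurent polynomial over~$\bQ$ with $\ct Q=1$ that vanishes to order at least two at central elements. For large~$p$,
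\[
a_{pn}\equiv\ct\bigl(P(z^p)^nQ(z)\bigr)=\ct(P^n)\pmod p .
\]
The weights of~$V$ span~$\bR^d$ and have mean zero. By the local limit theorem, we have $\ct(P^n)\gg(\dim V)^nn^{-d/2}$ along an arithmetic progression. On the other hand, $|P|$ reaches its maximum $\dim V$ only at central elements, and these maxima are non-degenerate. Thus $a_n\ll(\dim V)^nn^{-d/2-1}$, and Corollary~\ref{cor:criterion} gives the result.
\end{proof}

For $G=\mathrm{SU}(m)$ and $V=\mathrm{End}(\bC^m)$ with $m\ge2$, the number~$a_n$ counts the permutations of size~$n$ with no increasing subsequence of length $m+1$~\cite{Rai}.

\subsection{Algebraic series}

\begin{theorem}\label{thm:algebraic}
Let $f\in\cP$ be algebraic and not a polynomial, and let $\rho$ be its radius of convergence. Write $f(t)\sim K(\rho-t)^{-\tau}$ as $t\to\rho^-$. Then $\tau\ge1/2$. More precisely, if some exponent in the Puiseux expansion of~$f$ at~$\rho$ has denominator $q\ge2$ in lowest terms, then $\tau\ge1-1/q$.
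\end{theorem}

To move information from $t=0$ to $t=\rho$, we use a formula for the Cartier operators that is valid for all branches of an algebraic function at once. It is the formula of~\cite{BCCD}.

\begin{lemma}\label{lem:residue}
Let $E,Q\in\bF[t,y]$ have degree at most~$h$ in~$t$, and assume $\deg_yE\le D$ and $\deg_yQ<D$. There are polynomials $Q_0,\dots,Q_{p-1}$, satisfying the same degree bounds as~$Q$, such that
\[
\frac{Q(t,\varphi)}{E_y(t,\varphi)}=\sum_{r<p}t^r\left(\frac{Q_r(t,\varphi)}{E_y(t,\varphi)}\right)^p
\]
for every simple root~$\varphi$ of~$E$ in any extension of~$\bF(t)$. Here $E_y=\partial E/\partial y$.
\end{lemma}

\begin{proof}
Write $QE^{p-1}=\sum_{0\le r,s<p}t^ry^sQ_{r,s}^p$. The polynomials~$Q_{r,s}$ satisfy the degree bounds. Divide by~$E^p$ and take the residue at $y=\varphi$. The polar part of $(Q_{r,s}/E)^p$ is
\[
\bigl(Q_{r,s}(t,\varphi)/E_y(t,\varphi)\bigr)^p\,(y-\varphi)^{-p}.
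\]
The residue of $y^s(y-\varphi)^{-p}$ is~$1$ for $s=p-1$ and~$0$ for $s<p-1$. So we can take $Q_r:=Q_{r,p-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
The radius~$\rho$ is finite, and it is a singularity by Pringsheim's theorem. If all Puiseux exponents at~$\rho$ are integers, then $\rho$ is a pole and $\tau\ge1$. It therefore suffices to prove the last assertion.

Put $t=\rho-u^e$, with $e$ chosen so that the expansion of~$f$ at~$\rho$ is a Laurent series $\hat f\in\bC((u))$, valid for small $u>0$. Its order is~$-\mu$, where $\mu=e\tau\ge0$. Let $E(t,y)$ be the minimal polynomial of~$f$, of degrees $h$ in~$t$ and $D$ in~$y$. For $Q\in\bC[t,y]$ with $\deg_tQ\le h$ and $\deg_yQ<D$, set
\[
g_Q:=\frac{Q(t,f)}{E_y(t,f)}\in\bC((t)),\qquad
\hat g_Q:=\frac{Q(\rho-u^e,\hat f)}{E_y(\rho-u^e,\hat f)}\in\bC((u)).
\]
The map $Q\mapsto g_Q$ is injective. For $Q^*:=yE_y-DE$, we have $g_{Q^*}=f$ and $\hat g_{Q^*}=\hat f$. By Eisenstein's theorem, the coefficients of $f$ and~$\hat f$ lie in a finitely generated ring, so all these series can be reduced modulo a generic~$\fm$.

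Let $W$ be as in Theorem~\ref{thm:domination}, and let $\mathcal V$ be the space of those~$Q$ with $g_Q\in W$. For $Q\in\mathcal V$, domination gives $|g_Q(t)|\ll f(t)$ as $t\to\rho^-$. Hence
\begin{equation}\label{eq:pole}
\hat g_Q\in u^{-\mu}\bC[[u]]\qquad\text{for all }Q\in\mathcal V .
\end{equation}

Now take $\fm$ generic, and apply Lemma~\ref{lem:residue} to the reductions of $E$ and~$Q^*$. For the root~$\bar f$, the lemma shows that $g_{Q_r}=\Lambda_r\bar f$, which lies in~$\overline W$. The map $Q\mapsto g_Q$ remains injective modulo~$\fm$, and reduction commutes with intersection, so $Q_r\in\overline{\mathcal V}$. For the reduction of the root~$\hat f$, the same lemma and~\eqref{eq:pole} give
\[
\hat f\bmod\fm\ \in\ \sum_{r<p}(\bar\rho-u^e)^r\,u^{-p\mu}\,\bF[[u^p]] .
\]
So every exponent~$j$ that occurs in $\hat f\bmod\fm$ can be written
\begin{equation}\label{eq:digits}
j=es+pi\qquad\text{with integers $s\ge0$ and $i\ge-\mu$.}
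\end{equation}

Let $u^j$ occur in~$\hat f$, with $j/e=m/q$ in lowest terms and $q\ge2$. Its coefficient is non-zero modulo a generic~$\fm$. By Dirichlet's theorem, we can choose $\fm$ so that $p\equiv m\pmod q$ and $p>\max(|m|,e)$. In~\eqref{eq:digits}, the integer $e/q$ divides $j$ and~$e$, so $i=i'e/q$ with $i'\in\bZ$. The equation becomes $m=qs+pi'$. Hence $i'\equiv1\pmod q$ and $pi'\le m<p$, which forces $i'\le1-q$. We conclude that $\tau=\mu/e\ge-i'/q\ge1-1/q$.
\end{proof}

\section{Dyadic exponents in the general case}\label{sec:dyadic}

We now determine the possible asymptotic behaviours.

\begin{theorem}\label{thm:dyadic}
Let $f=\sum a_nt^n\in\cP$.
\begin{enumerate}
\item There is $M\ge1$ such that, on each residue class modulo~$M$, either $a_n$ is eventually zero or
\[
a_n\sim K\lambda^nn^\alpha(\log n)^\beta
\qquad\text{with $K,\lambda>0$, $\alpha\in\bZ[1/2]$, and $\beta\in\bN$.}
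\]
\item If $f$ is algebraic, then $\beta=0$, and either $\alpha\ge0$ or $\alpha=-2^{-j}$ for some $j\ge1$.
\end{enumerate}
Every pair $(\alpha,\beta)$ allowed by the first statement occurs for the diagonal of an $\bN$-rational series. Every dyadic~$\alpha$ allowed by the second occurs for such a diagonal that is algebraic.
\end{theorem}

In the next two subsections we fix a non-zero block sequence~$u_b$. The integers~$n$ with $nc+b\in A\bZ^J$ form a residue class, outside which $u_b$ vanishes. We let $n$ tend to infinity in this class.

We use Hoffman's bound~\cite{Hof}: the distance from a point to a non-empty polyhedron $\{s\mid Bs\le v\}$ is at most a constant times the largest amount by which the point violates an inequality. The constant depends on~$B$ but not on~$v$.

\subsection{Order of growth}

Let $\Pi:=\{k\in\bR_{\ge0}^J\mid Ak=c\}$. This polytope contains the point~$g/M$ of~\eqref{eq:interior}, whose coordinates are all positive. The entropy
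\[
\mathcal H(k):=\sum_i\sum_{j\in I_i}k_j\log\frac{x_jS_i(k)}{k_j}
\]
is continuous, concave, and homogeneous of degree one on~$\bR_{\ge0}^J$. It satisfies $w(k)\le e^{\mathcal H(k)}$. Define $\lambda$ by $\log\lambda=\max_\Pi\mathcal H$.

By Lagrange duality, there is $y\in\bR^d$ with $\mathcal H(k)-y\cdot Ak\le\log\lambda-y\cdot c$ for all $k\ge0$. Homogeneity then gives $\mathcal H(k)\le y\cdot Ak$ and $y\cdot c=\log\lambda$. Put
\[
\pi_j:=x_je^{-y\cdot A_j},\qquad
\sigma_i:=\sum_{j\in I_i}\pi_j,\qquad
D_i(k):=\sum_{j\in I_i}|k_j-\pi_jS_i(k)| .
\]
By Jensen's inequality, the part~$I_i$ contributes at most $S_i\log\sigma_i$ to $\mathcal H(k)-y\cdot Ak$, with equality exactly when $(k_j)_{j\in I_i}$ is proportional to $(\pi_j)_{j\in I_i}$. Hence $\sigma_i\le1$, and every maximizer~$k^*$ of~$\mathcal H$ on~$\Pi$ satisfies
\begin{equation}\label{eq:maximizer}
D_i(k^*)=0\qquad\text{for all }i.
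\end{equation}
For $\kappa>0$, define
\[
\Phi_\kappa(k):=\prod_i(1+S_i)^{(1-|I_i|)/2}\exp\Bigl(-\kappa\,\frac{D_i^2}{1+S_i}\Bigr).
\]

\begin{lemma}\label{lem:integral}
There are $\kappa,\kappa'>0$ such that
\[
\int_{n\Pi}\Phi_{\kappa}\ \ll\ \lambda^{-n}u_b(n)\ \ll\ \int_{n\Pi}\Phi_{\kappa'},
\]
where the integrals use the Lebesgue measure of dimension $\dim\Pi$.
\end{lemma}

\begin{proof}
If $Ak=nc+b$, then $w(k)=e^{y\cdot b}\lambda^n\prod_iw_i$, where $w_i:=S_i!\prod_{j\in I_i}\pi_j^{k_j}/k_j!$. If $\sigma_i=1$, Stirling's formula gives
\[
w_i\asymp(1+S_i)^{1/2}\prod_{j\in I_i}(1+k_j)^{-1/2}\,
\exp\Bigl(-\sum_{j\in I_i}k_j\log\frac{k_j}{\pi_jS_i}\Bigr).
\]
The sum in the exponential is $\asymp D_i^2/(1+S_i)$, because relative entropy with respect to a fixed positive probability vector is comparable to squared distance. If $D_i\le\varepsilon S_i$ for a small fixed~$\varepsilon$, the factor in front is $\asymp(1+S_i)^{(1-|I_i|)/2}$. Otherwise $D_i\asymp S_i$, and powers of $1+S_i$ can be absorbed in the exponential. If $\sigma_i<1$, then $D_i\asymp S_i$ always holds, and $(\min_j\pi_j)^{S_i}\le w_i\le\sigma_i^{S_i}$. In all cases we obtain $\Phi_\kappa(k)\ll\lambda^{-n}w(k)\ll\Phi_{\kappa'}(k)$ for suitable $\kappa,\kappa'$.

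It remains to compare sums with integrals. Since $D_i\le2S_i$, the function $\log\Phi_\kappa$ is Lipschitz on~$\bR^J_{\ge0}$. By Hoffman's bound, every solution $k\in\bN^J$ of $Ak=nc+b$ is at bounded distance from~$n\Pi$. Conversely, let $v\in n\Pi$ and fix a large constant~$h$. The point $(1-h/n)v+hg/M$ lies in~$n\Pi$, is at bounded distance from~$v$, and has all coordinates at least~$h/M$. Some integer solution of $Ak=nc+b$ lies within a distance of it that is independent of $n$ and~$h$, and this solution is non-negative if $h$ is large enough. Finally, $n\Pi$ contains the translate $(1-1/n)v+\Pi$, so a large fixed ball around~$v$ meets~$n\Pi$ in a set of measure~$\asymp1$. The sum and the integral of~$\Phi_\kappa$ are therefore comparable, and likewise for~$\Phi_{\kappa'}$.
\end{proof}

The next lemma is the source of the powers of~$2$.

\begin{lemma}\label{lem:lp}
Let $\Sigma$ be the simplex $1=s_0\ge s_1\ge\dots\ge s_r\ge s_{r+1}=0$. Let $\phi$ be a linear form in the~$s_j$ with coefficients in~$\frac12\bZ$, and let $\mathcal E$ be a finite family of pairs of indices. Put
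\[
I(L):=\int_{L\Sigma}\exp\Bigl(\phi(s)-\kappa\sum_{(j,l)\in\mathcal E}e^{2s_j-s_l}\Bigr)\,ds_1\cdots ds_r .
\]
As $L\to\infty$, either $I(L)$ decreases faster than every exponential, or $I(L)\asymp e^{\alpha L}L^\beta$ with $\alpha\in\bZ[1/2]$ and $\beta\in\bN$. The alternative and the pair $(\alpha,\beta)$ do not depend on $\kappa>0$.
\end{lemma}

\begin{proof}
Let $P\subset\Sigma$ be the polytope defined by $2s_j\le s_l$ for $(j,l)\in\mathcal E$. Let $v(s)$ be the maximum of~$0$ and the numbers $2s_j-s_l$. If $P$ is empty, then $v\gg L$ on~$L\Sigma$, and the first alternative holds.

Otherwise, let $\alpha$ be the maximum of~$\phi$ on~$P$, let $P'$ be the face where it is attained, and let $\beta:=\dim P'$. On a fixed neighbourhood of~$LP'$ in~$L\Sigma$, the integrand is $\gg e^{\alpha L}$, and this neighbourhood has volume~$\gg L^\beta$. This proves the lower bound.

For the upper bound, put $v'(s):=\max(0,\alpha L-\phi(s))$. Hoffman's bound, applied to $LP$ and~$LP'$, gives a constant~$C$ such that
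\[
\phi(s)-\alpha L\le Cv-v'\qquad\text{and}\qquad\dist(s,LP')\le C(v+v')
\]
on~$L\Sigma$. The sum over~$\mathcal E$ is at least $e^v-1$, and $(C+1)v-\kappa e^v$ is bounded above. So the integrand is $\ll e^{\alpha L}e^{-\dist(s,LP')/C}$, and its integral is $\ll e^{\alpha L}L^\beta$.

Finally, $\alpha$ is the value of~$\phi$ at a vertex of~$P$. Multiply by $1\pm\varepsilon$ all coordinates of this vertex that are not in $\{0\}\cup2^{\bZ}$. Each tight constraint has the form $s_j=s_l$ or $2s_j=s_l$, and it remains tight. So both new points lie in~$P$ for small~$\varepsilon$. As we started from a vertex, no coordinate has moved. Hence $\alpha\in\bZ[1/2]$.
\end{proof}

\begin{lemma}\label{lem:theta}
We have $u_b(n)\asymp\lambda^nn^\alpha(\log n)^\beta$ for some $\alpha\in\bZ[1/2]$ and $\beta\in\bN$.
\end{lemma}

\begin{proof}
Triangulate~$\Pi$ so that each form $k_j-\pi_jS_i$ has constant sign on each simplex. On the $n$th dilate of a simplex of dimension $r=\dim\Pi$, use barycentric coordinates $\xi_0,\dots,\xi_r\ge0$ with sum~$n$. Each $S_i$ and each~$D_i$ is a linear form in these coordinates with non-negative coefficients.

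Split the simplex according to the order of the coordinates, and consider the piece $\xi_0\ge\dots\ge\xi_r$. Put $s_0:=\log n$, $s_j:=\log(1+\xi_j)$ for $1\le j\le r$, and $s_{r+1}:=0$. On this piece, $1+D_i\asymp e^{s_j}$ and $1+S_i\asymp e^{s_l}$ for some indices $j,l$ depending on~$i$. Consequently
\[
1+\frac{D_i^2}{1+S_i}\asymp1+e^{2s_j-s_l}.
\]
In the coordinates $\xi_1\ge\dots\ge\xi_r\ge0$, the piece contains the region $1+\xi_1\le n/(r+1)$ and is contained in the region $1+\xi_1\le2n$. Up to constant factors, the integral of~$\Phi_\kappa$ over the piece is therefore bounded above and below by integrals $I(\log n+O(1))$ as in Lemma~\ref{lem:lp}. They have the same $\phi$ and~$\mathcal E$, and differ only in the constant~$\kappa$.

By~\eqref{eq:maximizer}, the function~$\Phi_\kappa$ is at least a fixed power of~$n$ near~$nk^*$. So the second alternative of Lemma~\ref{lem:lp} holds for at least one piece. Take the lexicographically largest pair $(\alpha,\beta)$ among the pieces and apply Lemma~\ref{lem:integral}.
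\end{proof}

\subsection{Absence of oscillation}

Enlarge~$M$ so that the relative interior of each face of~$\Pi$ contains a point of~$M^{-1}\bZ^J$.

\begin{lemma}\label{lem:ratio}
We have $\liminf u_b(n+M)/u_b(n)\ge\lambda^M$.
\end{lemma}

\begin{proof}
For each maximizer~$k^*$, there is $h\in\bN^J$ with the same support as~$k^*$ and with $Ah=Mc$. As $n\to\infty$ and $k/n\to k^*$, equation~\eqref{eq:maximizer} gives
\[
\frac{w(k+h)}{w(k)}\longrightarrow\prod_j(x_j/\pi_j)^{h_j}=e^{y\cdot Ah}=\lambda^M .
\]
Fix $\varepsilon>0$. By compactness, there are finitely many such vectors~$h_\nu$ and compactly supported continuous functions $\psi_\nu\ge0$ with the following properties. The sum of the~$\psi_\nu$ is at most~$1$, and equals~$1$ near the set of maximizers. For large~$n$, we have $w(k+h_\nu)\ge(1-\varepsilon)\lambda^Mw(k)$ whenever $\psi_\nu(k/n)>0$. Summing over the solutions of $Ak=nc+b$ and using uniform continuity, we get
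\[
u_b(n+M)\ge\sum_{\nu,k}\psi_\nu\Bigl(\frac{k+h_\nu}{n}\Bigr)w(k+h_\nu)
\ge(1-\varepsilon)\lambda^M\sum_{\nu,k}\psi_\nu\Bigl(\frac kn\Bigr)w(k)-o(u_b(n)).
\]
The terms with $k/n$ outside a fixed neighbourhood of the maximizers contribute $O((\lambda-\delta)^n)$ to~$u_b(n)$, for some $\delta>0$. By Lemma~\ref{lem:theta}, the last sum is thus $(1-o(1))\,u_b(n)$.
\end{proof}

\begin{lemma}\label{lem:limit}
On each residue class modulo~$M$ contained in our class, the ratio $u_b(n)/(\lambda^nn^\alpha(\log n)^\beta)$ has a positive limit.
\end{lemma}

\begin{proof}
Put $v_m:=u_b(Mm+n_0)$. Its generating series satisfies a Fuchsian equation with rational exponents. Singularity analysis \cite[Chapters VI and~VII]{FS} gives
\[
v_m=\lambda^{Mm}m^{\alpha'}(\log m)^{\beta'}\bigl(\chi(m)+o(1)\bigr),
\]
where $\chi(m)=\sum_\zeta c_\zeta\zeta^m$ is a non-zero finite sum with $|\zeta|=1$. Since $\chi$ is bounded and does not tend to zero, Lemma~\ref{lem:theta} shows that $(\alpha',\beta')=(\alpha,\beta)$.

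By Lemma~\ref{lem:ratio}, the sequence $\chi(m+1)-\chi(m)$ is the sum of a non-negative sequence and a sequence tending to zero. Its mean value is zero, so its absolute value has mean zero as well. By Parseval's identity, $c_\zeta(\zeta-1)=0$ for all~$\zeta$. Hence $\chi$ is constant.
\end{proof}

\subsection{Determination of the exponents}

\begin{proof}[Proof of Theorem~\ref{thm:dyadic}]
For the first statement, take a common modulus for the block sequences in~$f$, apply Lemma~\ref{lem:limit}, and keep the largest terms on each class. They are positive, so they do not cancel.

For the second, a section of~$f$ is again algebraic and in~$\cP$, so we may assume $M=1$. By Theorem~\ref{thm:algebraic}, we have $f(t)\asymp(\rho-t)^{-\tau}$ with $\tau\ge1/2$. Summing the asymptotic formula for~$a_n$ shows that $\alpha=\tau-1$ and $\beta=0$. If $\alpha<0$ has denominator $q=2^j$, the same theorem gives $\alpha\ge-1/q$, and therefore $\alpha=-1/q$.

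It remains to give examples. They are multiple sums of products of binomial coefficients with affine arguments, and such sums are diagonals of $\bN$-rational series by \cite[Main Theorems 1.2 and~1.3]{GP}. Let $v_k\sim K\mu^kk^\alpha$ be such a sum, with $\mu$ a positive integer and $\alpha>-1$. Then
\[
v'_n:=\sum_{k=0}^n\binom{2n}{n+k}\mu^{n-k}v_k
\]
is again such a sum. The Gaussian approximation of $\binom{2n}{n+k}$ by $4^ne^{-k^2/n}/\sqrt{\pi n}$ gives
\[
v'_n\sim\frac{K\,\Gamma((\alpha+1)/2)}{2\sqrt\pi}\,(4\mu)^n\,n^{\alpha/2}.
\]
Let $v(t)$ and $C(t)$ be the generating series of $v_k$ and~$C_k$. That of~$v'_n$ is $v(t\,C(\mu t)^2)/\sqrt{1-4\mu t}$, which is algebraic if $v(t)$ is. Starting from $\binom{k+m}{m}$ or from $\binom{2k}{k}$ and iterating, we obtain algebraic examples with all exponents $m2^{-j}$ for $m,j\in\bN$, and $-2^{-j}$ for $j\ge1$.

Termwise multiplication by $\binom{2n}{n}$ lowers~$\alpha$ by~$1/2$. Termwise multiplication by $\sum_{k\le n}\binom{2k}{k}^216^{n-k}\sim\pi^{-1}16^n\log n$ raises~$\beta$ by~$1$. This produces all of $\bZ[1/2]\times\bN$.
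\end{proof}

\begin{remark}
The first step of this construction already contradicts \cite[Conjecture~4.5]{GP}:
\[
\sum_{k=0}^n\binom{2n}{n+k}\binom{2k}{k}4^{n-k}\sim\frac{\Gamma(1/4)}{2\pi}\,16^n\,n^{-1/4}.
\]
\end{remark}

\section{Bounds for exponents from differential equations}\label{sec:order}

For $f\in\cP$, let $\ell(f)$ be the highest power of $\log t$ that occurs in a solution at $t=0$ of the minimal differential operator of~$f$. It is less than the order of that operator, and it is zero when $f$ is algebraic. The next theorem therefore extends the inequality $\tau\ge1/2$ of Theorem~\ref{thm:algebraic} to all positive diagonals.

\begin{theorem}\label{thm:order}
Let $f=\sum a_nt^n\in\cP$, and suppose that \eqref{eq:asympt} holds on an arithmetic progression, with $K>0$. Then
\[
\alpha\ge-\frac{\ell(f)+1}{2}.
\]
In particular, every non-zero linear differential operator over~$\bC(t)$ that annihilates~$f$ has order at least~$-2\alpha$.
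\end{theorem}

Both bounds are attained by $a_n=\binom{2n}{n}^r$ for every $r\ge1$: here $\alpha=-r/2$, and $f$ satisfies a hypergeometric equation of order~$r$.

The proof compares two filtrations on the class of the cycle in~\eqref{eq:period}. Lemma~\ref{lem:shift} places its variation around the dominant singularity deep in the Hodge filtration, while $\ell(f)$ bounds the weights that $f$ can detect.

\subsection{Limit mixed Hodge structures}

We use the following standard facts \cite{SZ,Sai,PS}. Fix a block. Over a Zariski open set $S\subset\bC^*$, the duals of the spaces $H^{d-1}(U_t,\bQ)(d-1)$ form an admissible variation of mixed Hodge structure~$H$. Its monodromy preserves a lattice, and $F^0H=H$. The cycles~$\gamma_t$ define a multivalued flat rational section~$\gamma$ of~$H$.

At each puncture of~$S$, an admissible variation has a limit mixed Hodge structure, and taking the limit is an exact tensor functor. Let $\sN$ be the logarithm of the unipotent part of the local monodromy. Write $W$ for the weight filtration of the variation and $\widetilde W$ for that of the limit. Then $\sN$ is a morphism of type $(-1,-1)$, and
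\begin{equation}\label{eq:monodromy}
\sN^i\colon\Gr^{\widetilde W}_{w+i}\Gr^W_w\longrightarrow\Gr^{\widetilde W}_{w-i}\Gr^W_w
\qquad\text{is an isomorphism for all $i\ge0$.}
\end{equation}
By the theorem of the fixed part, the monodromy invariants of an admissible variation form a constant subvariation.

The cycle~$\gamma_t$ lies in the Milnor fibre of the monomial~$z^c$ at the origin. This fibre is homotopy equivalent to a union of $(d-1)$-tori, and its cohomology in degree $d-1$ has type $(d-1,d-1)$. Restriction to it is a morphism from the limit mixed Hodge structure. Hence, in the limit of~$H$ at $t=0$, the class~$\gamma$ spans a Hodge substructure of type~$(0,0)$.

The first lemma is a form of Andr\'e's normality theorem~\cite{And}.

\begin{lemma}\label{lem:span}
Let $H$ be an admissible variation on~$S$ whose monodromy preserves a lattice. The local system generated under monodromy by a mixed Hodge substructure of the limit at $t=0$ is a subvariation.
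\end{lemma}

\begin{proof}
Let $\mathcal G$ be the Tannakian group of the category of variations generated by~$H$, with the limit at~$0$ as fibre functor. It contains the Zariski closure~$G$ of the monodromy group and the Mumford--Tate group~$P$ of the limit.

By Chevalley's theorem, $G$ is the stabilizer of a rational line in a tensor construction on~$H$. The monodromy acts on this line by~$\pm1$. Passing to the tensor square, we see that $G$ is the pointwise stabilizer of its space of invariants in some tensor construction. That space is $\mathcal G$-stable by the theorem of the fixed part, so $G$ is normal in~$\mathcal G$.

The representations of $\mathcal G/G$ are constant variations, and these are determined, with their subobjects, by their limits. So $P$ maps onto $\mathcal G/G$. Thus $\mathcal G=GP$, and the $G$-span of a $P$-stable subspace is $\mathcal G$-stable.
\end{proof}

Now fix $\rho\in\bC^*$ and a path in~$S$ along which $\gamma$ and the series $\langle R\rangle$ are continued to a neighbourhood of~$\rho$. For rational $a\in(0,1]$, let $H^{(a)}$ be the generalized eigenspace of the local monodromy for the eigenvalue $e^{2\pi\mathrm ia}$ in the limit at~$\rho$. Let $\gamma^{(a)}$ be the component of~$\gamma$ in it. We say that a function on~$U$ has \emph{excess at most~$k$} if it is a linear combination of functions
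\[
z^v\prod_iQ_i^{-1-m_i}\qquad\text{with $v\in\bZ^d$, $m_i\in\bN$, and $\textstyle\sum_im_i\le k$.}
\]
Put $\theta:=t\,d/dt$.

\begin{lemma}\label{lem:lift}
Let $k\in\bN$, and let $\xi$ be a linear form on~$H^{(a)}$ that vanishes on $F^{k+1}H^{(a)}$. There are functions $R_0,\dots,R_k$, with $R_j$ of excess at most $k-j$, such that
\[
\sum_{j=0}^k\theta^j\langle R_j\rangle
=(\rho-t)^{a-1}\sum_{m\ge0}\frac{\xi(\sN^m\gamma^{(a)})}{m!}
\Bigl(\frac{\log(\rho-t)}{2\pi\mathrm i}\Bigr)^m+\cdots
\]
near~$\rho$, where the omitted terms involve larger powers of $\rho-t$.
\end{lemma}

\begin{proof}
Let $\cM$ be the direct image in degree zero of the D-module~$\cO_U$ under $t\colon U\to\bC^*$. It underlies a mixed Hodge module~\cite{Sai}, and over~$S$ it is the Gauss--Manin bundle dual to~$H$. Index its Hodge filtration so that $F_k\cM$ is the annihilator of $F^{k+1}H$ over~$S$.

Let $V^\bullet$ be the Kashiwara--Malgrange filtration at~$\rho$. By Saito's description of nearby cycles, $\Gr_V^{a-1}\cM$ is dual to~$H^{(a)}$, and $F_k\cM$ induces on it the annihilator of $F^{k+1}H^{(a)}$. The duality is given by the terms of exponent $a-1$ in the periods, as in the statement. Since $\bC^*$ is affine, $\xi$ is the class of a global section~$\eta$ of $F_k\cM\cap V^{a-1}\cM$. We must show that the period of~$\eta$ over~$\gamma$ has the stated form.

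The global sections of~$\cM$ form the top cohomology of the complex $\Omega^\bullet(U)[\partial_t]$ with differential $d-dt\wedge\partial_t$. Those of $F_k\cM$ are the image of the hypercohomology of the $k$th filtered piece of the corresponding complex of sheaves, taken on a compactification of~$(\bC^*)^d$ over~$\bC^*$. This map factors through restriction to~$(\bC^*)^d$, which is affine. So $\eta$ is represented by an element
\[
\sum_{j=0}^kR'_j\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d}\otimes\partial_t^j,
\qquad R'_j\in F_{k-j}\cO(*D),
\]
where $D$ is the reduced divisor of $\prod_iQ_i$ in the torus.

The Hodge filtration satisfies $F_m\cO(*D)\subset\cO((m+1)D)$. Moreover, the subadditivity theorem of Musta\c t\u a and Popa~\cite{MP} states that, when $D'+D''$ is reduced,
\[
F_m\cO(*(D'+D''))\subset\sum_{m'+m''=m}F_{m'}\cO(*D')\cdot F_{m''}\cO(*D'').
\]
Applied to the irreducible components of~$D$, these inclusions show that $R'_j$ has excess at most $k-j$. Up to constant factors, the period of~$\eta$ is the sum of the series $(d/dt)^j(t^{-1}\langle R'_j\rangle)$. This has the required form, because $t=z^c$ is a monomial.
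\end{proof}

\subsection{Comparison of the two filtrations}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
A section of~$f$ modulo~$M$ is a combination of the functions $t^{-r/M}f(\zeta t^{1/M})$ with $\zeta^M=1$. Passing to it does not increase~$\ell(f)$, so we may assume that \eqref{eq:asympt} holds for all large~$n$. Put $\ell:=\ell(f)$, $\rho:=1/\lambda$, and $\sigma:=-\alpha$. We may assume $\sigma>0$.

Let $H$ be the direct sum of the variations attached to the non-zero block sequences in~$f$, and let $\gamma$ be the sum of their cycles. Continue~$\gamma$ to~$\rho$ inside the disc $|t|<\rho$. After adding a Laurent polynomial, which does not change~$\ell$, the series~$f$ is the period over~$\gamma$ of an algebraic section~$\omega$ of the dual bundle.

\smallskip
\emph{The Hodge filtration.} The coefficient of~$z^{nc}$ in $z^v\prod_iQ_i^{-1-m_i}$ is obtained from~$u_{-v}(n)$ by inserting the factors $\binom{S_i+m_i}{m_i}$ in each term. We have $S_i=O(n)$ and $a_{n+N}\ll a_n$ for fixed~$N$. By Lemma~\ref{lem:shift}, the series $g:=\sum_j\theta^j\langle R_j\rangle$ of Lemma~\ref{lem:lift} therefore has coefficients $O(n^ka_n)$. For large~$m$ and every $\varepsilon>0$, this gives
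\[
|g^{(m)}(t)|\ll(\rho-t)^{\sigma-k-1-m-\varepsilon}\qquad(t\to\rho^-).
\]
If $g$ has a non-holomorphic term of exponent $a-1$, then $|g^{(m)}(t)|\gg(\rho-t)^{a-1-m}$. This is impossible when $k<\sigma-a$. Applying this to every~$\xi$ and every block, and recalling that $F^0H=H$, we obtain
\begin{equation}\label{eq:hodge}
\sN^j\gamma^{(a)}\in F^{\lceil\sigma-a\rceil}
\qquad\text{if $a<1$ and $j\ge0$, or if $a=1$ and $j\ge1$.}
\end{equation}

\smallskip
\emph{The weight filtration.} Let $\sN_0$ denote the operator~$\sN$ at $t=0$. Let $H_1\subset H$ be generated under monodromy by~$\gamma$, and let $H_0\subset H_1$ be generated by $\sN_0^{\ell+1}H_1$. Both are subvariations by Lemma~\ref{lem:span}. Put $H':=H_1/H_0$.

Pairing with~$\omega$ is a monodromy-equivariant map from~$H_1$ to the solution space of the minimal operator of~$f$. Since $\sN_0^{\ell+1}$ vanishes on that space, the map factors through~$H'$. Let $w$ be the highest weight of~$H'$. The image of~$\gamma$ generates $\Gr^W_wH'$, so it is non-zero, and it has weight~$0$ in the limit at~$0$. By~\eqref{eq:monodromy}, $\sN_0^w\ne0$ on~$H'$. Hence $w\le\ell$, that is, $H'=W_\ell H'$.

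Now consider the limit of~$H'$ at~$\rho$. By~\eqref{eq:monodromy}, the map induced by~$\sN$ on $\Gr^{\widetilde W}_m$ is injective for $m>\ell$, and it is injective on $W_{\ell-1}\Gr^{\widetilde W}_\ell$. Also, in the limit of the pure variation $\Gr^W_\ell H'$, the space $\ker\sN\cap\operatorname{im}\sN$ has weights at most $\ell-1$. It follows that
\begin{equation}\label{eq:weights}
\ker\sN\subset\widetilde W_\ell
\qquad\text{and}\qquad
\ker\sN\cap\operatorname{im}\sN\subset\widetilde W_{\ell-1}.
\end{equation}

\smallskip
\emph{Conclusion.} The point~$\rho$ is a regular singularity of~$f$ by Pringsheim's theorem. It is not a pole, because $a_n\rho^n\to0$. So $f$ is not single-valued around~$\rho$, and the local monodromy does not fix the image of~$\gamma$ in~$H'$. Hence one of the vectors in~\eqref{eq:hodge} has a non-zero image~$x$ in~$H'$. Choosing $j$ maximal, we may assume $\sN x=0$.

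In a mixed Hodge structure, $F^i\cap\overline{F^{i'}}\cap\widetilde W_m=0$ whenever $i+i'>m$. Suppose first that $a<1$. Since $\gamma$ is rational, the complex conjugate of~$x$ is the image of $\sN^j\gamma^{(1-a)}$. Then \eqref{eq:hodge} and~\eqref{eq:weights} give
\[
(\sigma-a)+(\sigma-1+a)\le\ell .
\]
If $a=1$, then $x$ is rational and lies in the image of~$\sN$, so $2(\sigma-1)\le\ell-1$. In both cases $2\sigma\le\ell+1$.
\end{proof}

\begin{remark}
Suppose that $f\in\cP$ is also the diagonal of a rational series over~$\bQ$ in $d\ge2$ variables, with coefficients of any sign. Then $\ell(f)\le d-2$ by~\cite{HK}, so $\alpha\ge-(d-1)/2$. Thus, when cancellations in such a representation push the exponent below $-(d-1)/2$, they cannot be removed by adding variables. The Catalan numbers are the case $d=2$. The conditions obtained in this paper are necessary, and we do not claim that they characterize positive diagonals.
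\end{remark}

\end{document}
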